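\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathsf B}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{\on{loc}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ad}{\on{ad}}

\title[PL T-duality to all loop orders]{Vertex algebras and Poisson-Lie T-duality to all loop orders}
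\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Poisson-Lie T-duality, with or without spectators, is compatible with the renormalization group flow of the bosonic $\sigma$-model to all orders of perturbation theory. This was previously known up to two loops. The main step is to show that, after a universal redefinition of the couplings, the $\beta$-function of every $\sigma$-model can be written using only the operations of a vertex algebra. Dual models then come from different homomorphisms out of one vertex algebra. As examples, we obtain the all-loop renormalizability of the Yang-Baxter $\sigma$-model with one running coupling and the all-loop scale invariance of the Poisson-Lie duals of the WZW model.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Riemannian metric $g$ and a 2-form $B$ on an $n$-dimensional manifold determine a 2-dimensional $\sigma$-model. With $Q=g+B$, a map $X$ from the complex plane to the target has the weight
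\begin{equation}\label{weight}
\exp\Bigl(-\frac1\hbar\int Q_{ik}(X)\,\partial X^i\,\db X^k\Bigr),
\end{equation}
where $\hbar$ is proportional to $\alpha'$. After renormalization $Q$ depends on the scale. Its rate of change is the $\beta$-function $\beta^\sigma(Q)$, a power series in $\hbar$ that starts with the Ricci tensor.

Poisson-Lie (PL) T-duality \cite{KS} starts from a quadratic Lie algebra $\g$ with a generalized metric $\g=V_+\oplus V_-$. Each Lagrangian subalgebra $\h\subset\g$ gives a $\sigma$-model with the target $\mathsf G/\mathsf H$, and these models are classically equivalent up to finitely many degrees of freedom. Whether the equivalence survives quantization has been asked since the duality was found \cite{AKT,TvU}. For the renormalization group the question has two parts. Is this family of models preserved by the flow? If so, is the induced flow of $V_\pm$ independent of $\h$?

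We show that the answer to both is yes, to all orders in $\hbar$, once the backgrounds receive quantum corrections. There is a vector field $\beta^\g=\sum_{\ell\ge1}\hbar^\ell\beta_\ell$ on the space of generalized metrics in $\g$, where $\beta_\ell$ is a universal combination of contractions of $2\ell$ structure constants. For every $\h$ and every renormalization scheme, its flow lines give solutions of the renormalization group equation on $\mathsf G/\mathsf H$, up to the usual scale-dependent field redefinition. The corrections to the background are given by a single map $\Phi$, which depends on $n$ and on the scheme, but not on $\g$ or $\h$. The compatibility also holds with spectators. The precise statements are Theorems \ref{thm:sigma} and \ref{thm:PL}.

The idea of the proof is as follows. Choose a frame $e_a=(v_a,\alpha_a)$ of the subbundle $V_-=\{(v,-Q(\cdot,v))\}\subset T\oplus T^*$. The exponent in \eqref{weight} is obtained by eliminating $p$ and $A$ from
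\begin{equation}\label{first}
\frac1\hbar\int\Bigl(-p_i\,\db x^i+A^a\bigl(v_a^i(x)\,p_i+\alpha_{ai}(x)\,\partial x^i\bigr)\Bigr).
\end{equation}
This is a holomorphic $\beta\gamma$-system $(p,x)$ in which the multipliers $A^a$ constrain $n$ currents. We regularize only the propagator of $A$. The counterterms then lie in the vertex algebra generated by the currents, and in the Poisson-Lie case this algebra does not depend on $\h$. Most of the work goes into proving that this procedure really renormalizes the $\sigma$-model, and that changes of the frame can be undone within the same vertex algebra.

At one loop the compatibility was proved in \cite{VKS,SS}, and in full generality by \v Severa and Valach \cite{SV1,SV}. Our strategy is modelled on theirs: they make the Ricci tensor natural under pullbacks of Courant algebroids, and we make the whole $\beta$-function natural under homomorphisms of vertex algebras. The first $\alpha'$-correction and the two-loop flow were treated in \cite{BW,CM,HR}, where frame-dependent corrections of the background already appear; see \cite{GH} for recent two-loop work. An all-order argument in the abelian case is due to Sen \cite{Sen}, and the Chern-Simons picture of \cite{PSY} predicts independence of $\h$. The use of constrained chiral currents goes back to the formal path integral arguments of \cite{AKT,TvU}. Perturbation theory around $\beta\gamma$-systems was applied to $\beta$-functions, in a different first-order formulation, in \cite{LMZ,GLS}.

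Our results are perturbative and local: couplings are formal power series in $\hbar$ and in coordinates at a point of the target, and we do not claim that $\Phi$ is covariant. We do not treat the dilaton, dressing cosets, or supersymmetry. It is argued in \cite{HW,HKW} that at order $\alpha'^3$ the effective action for $g$, $B$ and the dilaton has no manifestly $O(d,d)$-invariant form. We construct no action. We do obtain variables in which the $\beta$-function is $O(d,d)$-covariant, and an explicit four-loop comparison with those papers remains to be done.

Section 2 reviews renormalization in the form that we need. Section 3 constructs a $\beta$-function from vertex algebra operations, and Section 4 identifies it with the $\beta$-function of the $\sigma$-model. PL T-duality is treated in Section 5, and Section 6 contains examples.

\section{Renormalization schemes}

We use the Euclidean Epstein-Glaser approach \cite{Ke,BDF}, which was applied to the one-loop flow of the $\sigma$-model in \cite{CDDR}. The lemmas of this section are variants of standard results. We prove them because we need holomorphic fields and explicit recursions.

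Integrals over $\C$ are taken w.r.t.\ the Lebesgue measure divided by $\pi$, so that $\db(1/z)=\delta$. We write $Pf=\frac1z*f$. Repeated indices are summed.

\subsection{Families and schemes}

Consider finitely many bosonic fields, each with a \emph{weight} $(h,\bar h)\in\mathbb Z_{\ge0}^2$. The derivatives $\partial$ and $\db$ have the weights $(1,0)$ and $(0,1)$. Some fields may be declared \emph{holomorphic}. A \emph{configuration} on an open subset of $\C$ assigns to each field a smooth function, which is holomorphic if the field is. The propagators are $\hbar$ times functions of $z\ne w$ that are smooth, and holomorphic in the argument of any holomorphic field.

An \emph{operator} is a polynomial in the fields and their derivatives. A \emph{Lagrangian} is a finite sum $L=\lambda^\mu\mathcal O_\mu$, where $\mathcal O_\mu$ are monomials of weights $w_\mu\le(1,1)$ and the \emph{sources} $\lambda^\mu$ are in $C_c^\infty(\C)$. We give $\lambda^\mu$ the weight $(1,1)-w_\mu$. There is also a \emph{degree}: fields and their derivatives have degree $1$, $\hbar$ has degree $2$, and $\lambda^\mu$ has degree $2-\deg\mathcal O_\mu$. Other collections of sources, with weights between $(0,0)$ and $(1,1)$, are allowed as well.

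A \emph{functional of order $N$} is, for any finite set of sources, a finite $\C[\hbar]$-linear combination of expressions
$$\int t(z_1,\dots,z_N)\prod_{k=1}^N\lambda^{\mu_k}(z_k)\,\mathcal O_k(z_k),$$
where $t$ is a translation-invariant distribution and $\mathcal O_k$ are operators. It is evaluated on configurations defined near the supports of the sources.

Dilations act on fields and sources by $\phi_\tau(z)=e^{-(h+\bar h)\tau}\phi(e^{-\tau}z)$, and rotations act with the spin $h-\bar h$. Put $F^\tau(\lambda,\phi)=F(\lambda_\tau,\phi_\tau)$. We call $F$ \emph{marginal} if it has degree 2, is rotation invariant, and is annihilated by a power of the generator of dilations.

A \emph{local map} is a series $Z=\sum_{N\ge1}Z_N$, where $Z_N$ is a differential polynomial in sources and fields, with coefficients in $\C[\hbar]$, of order $N$ in the sources, of weight $(1,1)$ and of degree 2. Its values are Lagrangians. For functionals with disjointly supported sources, $F\star F'$ denotes the sum over all Wick contractions between $F$ and $F'$.

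\begin{defn}
A \emph{family} is a series $S=\exp(\hbar^{-1}\sum_{N\ge1}W_N)$, with $W_N$ marginal of order $N$, such that
\begin{equation}\label{fact}
S(\lambda+\lambda')=S(\lambda)\star S(\lambda')\quad\text{if }\on{supp}\lambda\cap\on{supp}\lambda'=\emptyset.
\end{equation}
A \emph{scheme} is a family $S(L)$, defined on all Lagrangians, with $W_1=\int L$. An \emph{insertion} in a scheme $S$ is a series $I$ such that $S+\epsilon I/\hbar$ is a family modulo $\epsilon^2$. It may depend on additional sources, and $L$ may be restricted to a subspace.
\end{defn}

If $S$ is a scheme and $Z,\xi$ are local maps, then $S\circ Z$ is a family and
$$S[\xi]:=\hbar\,\tfrac{d}{d\epsilon}\big|_{0}S(L+\epsilon\xi)$$
is an insertion. We now show that there are no others. Call $D$ \emph{additive} if $D(\lambda+\lambda')=D(\lambda)+D(\lambda')$ for disjoint supports.

\begin{lem}\label{lem:loc}
If $D$ is marginal, additive and of order $N\geq1$, then each $\delta D/\delta\lambda^\mu(z)$ is a differential polynomial in sources and fields, of the weight complementary to that of $\lambda^\mu$. Hence
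$$D=\int\loc D,\qquad \loc D:=\frac1N\,\lambda^\mu\frac{\delta D}{\delta\lambda^\mu}.$$
\end{lem}
\begin{proof}
Near a point of $\C^N$ outside the total diagonal, the $z_k$'s split into two non-empty groups lying in disjoint open sets. By additivity the kernel of $D$ vanishes there. So $\delta D/\delta\lambda^\mu(0)$, which is well defined by translation invariance, depends only on the germs at $0$ of the sources, and thus only on the germs of the fields.

It is a continuous polynomial function of sources and configurations on a disc. On polynomial sources and configurations it is a series of monomials in their Taylor coefficients. Dilations and rotations act diagonally on these monomials, so by marginality only the finitely many monomials of the stated weight occur. Since polynomials are dense, this proves the first claim. The second is Euler's identity.
\end{proof}

\begin{lem}\label{lem:main}
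Let $S$ be a scheme. Every family $S'$ is of the form $S\circ Z$, and every insertion $I$ is of the form $S[\xi]$, where the local maps $Z$ and $\xi$ are given by
$$Z_N=\hbar\loc\,(S'-S\circ Z_{<N})_N,\qquad \xi_N=\loc\,(I-S[\xi_{<N}])_N.$$
A total derivative may be added at each step.
\end{lem}
\begin{proof}
If two families, or two insertions, agree below order $N$, then by \eqref{fact} their difference in order $N$ is additive. Lemma \ref{lem:loc} applies. As $W_1=\int L$, the new term $Z_N$ or $\xi_N$ removes the difference.
\end{proof}

\subsection{Minimal subtraction}

We use analytic regularization \cite{Sp,DFKR}. The distribution
$$G_s(z)=\frac{1-|z|^{2s}}s,\qquad G_0(z)=-\log|z|^2,$$
is holomorphic for $\on{Re}s>-1$. Suppose that the propagators between holomorphic fields are multiples of $\hbar(z-w)^{-h-h'}$, that those between the other fields are the derivatives of $\hbar G_0(z-w)$ dictated by the weights, and that there are no mixed ones.

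A rational function $f$ on $\C^N$ has a \emph{principal value}. It is the value at $t=0$ of the analytic continuation of $|\Delta|^{2t}f$, for any holomorphic $\Delta\not\equiv0$ vanishing on the poles \cite{HL,At,Bj}. It is independent of $\Delta$, linear in $f$, local, and covariant under affine maps. It commutes with holomorphic derivatives and with tensor products.

Let $\mathcal Z(L)$ be the sum over all contractions of holomorphic fields between distinct vertices in $\exp(\int L/\hbar)$, with each product of propagators replaced by its principal value. This expression also makes sense for non-holomorphic configurations. Let $S_s(L)$ be obtained from $\mathcal Z(L)$ by contracting the remaining fields between distinct vertices, with $G_s$ in place of $G_0$.

For $\on{Re}s\gg0$ these propagators have as many continuous derivatives as we like, so each graph is well defined. It extends meromorphically in $s$. Indeed, with the factor $|\Delta|^{2t}$ included it is meromorphic in $(s,t)$, with poles on hyperplanes, by resolution of singularities \cite{At}, and $t=0$ is not among these hyperplanes. The word \emph{regular} will mean holomorphic at $s=0$.

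\begin{lem}\label{lem:MS}
Define $L_s=L+\sum_{N\ge2}Z_N(L)$ recursively by
$$Z_N=-\hbar\loc\bigl(\text{polar part at $s=0$ of }S_s(L+Z_{<N})_N\bigr).$$
Then $S_s(L_s)$ is regular and its value $S(L)$ at $s=0$ is a scheme. We have $Z_N=O(\hbar)$, and modulo $\hbar$ the series $\hbar\log S$ is the sum of tree graphs.

Let $S_s\{\mathcal O(z)\}$ denote $S_s(L_s)$ with one additional vertex $\mathcal O$ at $z$. For each operator $\mathcal O$ of weight $\le(1,1)$ there is a unique series $\mathcal O_s$ of differential polynomials in sources and fields, of the same weight, such that $\mathcal O_s-\mathcal O$ contains only negative powers of $s$ and $S_s\{\mathcal O_s(z)\}$ is regular.
\end{lem}
\begin{proof}
Each graph is a finite sum of terms that dilations multiply by $e^{2ks\tau}$, with $k\in\mathbb Z$. So the Laurent coefficients of $\hbar\log S_s$ are marginal. Moreover $S_s$ satisfies \eqref{fact}, with propagators that are regular in $s$. If all orders below $N$ are regular, the polar part in order $N$ is therefore additive, and $Z_N$ removes it by Lemma \ref{lem:loc}. A tree is a tensor product of regular distributions in the differences along its edges, so poles come only from graphs with loops.

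For the last claim apply the same induction to $\int u(z)S_s\{\mathcal O_s(z)\}$, subtracting $\delta/\delta u(z)$ of the polar part. Uniqueness holds because the lowest-order term of $S_s\{\mathcal O'(z)\}$ is the lowest-order term of $\mathcal O'(z)$.
\end{proof}

We write $\{\mathcal O\}(z)$ for the value of $S_s\{\mathcal O_s(z)\}$ at $s=0$.

\subsection{The $\beta$-function of the $\sigma$-model}\label{sec:betasigma}

Take fields $X^1,\dots,X^n$ of weight $(0,0)$, with the propagator $\hbar\,\delta^{ik}G_0(z-w)$.

\begin{defn}
A \emph{$\sigma$-model scheme} is a scheme $S^\sigma$ for these fields that depends only on the functional $\int L$, and for which $\hbar\log S^\sigma$ modulo $\hbar$ is the sum of tree graphs.
\end{defn}

Minimal subtraction is an example, and by Lemma \ref{lem:main} any two such schemes differ by a local map. Looking at the lowest order in which $\int\xi\neq0$, we see that
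\begin{equation}\label{inj}
S^\sigma[\xi]=0\quad\Longrightarrow\quad{\textstyle\int}\xi=0.
\end{equation}

For a symmetric kernel $G$ put
$$\E_G=\exp\Bigl(\frac\hbar2\iint G(z,w)\frac{\delta^2}{\delta X^i(z)\,\delta X^i(w)}\Bigr).$$
As $G_0(e^\tau z)=G_0(z)-2\tau$, the rescaled series $\E_{2\tau}(S^\sigma)^\tau$ is again a family. The \emph{$\beta$-function} is the local map $\beta^\sigma$, unique up to total derivatives, such that
\begin{equation}\label{betadef}
\hbar\,\tfrac d{d\tau}\big|_0\,\E_{2\tau}(S^\sigma)^\tau=S^\sigma[\beta^\sigma].
\end{equation}

To pass to constant couplings, let $\mathcal Q$ be the set of matrices $Q_{ik}\in\C[[X,\hbar]]$ equal to $\frac12\delta_{ik}$ at $X=\hbar=0$, taken modulo closed 2-forms. Set
$$L=-\psi\,(Q_{ik}-\tfrac12\delta_{ik})\,\partial X^i\db X^k,$$
where $\psi\in C_c^\infty(\C)$ equals $1$ on a disc. All terms of $L$ have degree $\ge3$ in the fields and $\hbar$. For such an $L$, only finitely many terms of a local map contribute in each degree. On the disc, $\beta^\sigma(L)$ has constant coefficients and weight $(1,1)$. Up to a total derivative it thus equals $-\dot Q_{ik}\partial X^i\db X^k$, and its Euler-Lagrange expression determines $\dot Q$ modulo closed 2-forms. This defines the vector field $\dot Q=\beta^\sigma(Q)$ on $\mathcal Q$. Other local maps are evaluated \emph{at constant sources} in the same way.

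\section{A $\beta$-function made of vertex algebra operations}

\subsection{The chiral system}

We take holomorphic fields $x^i$ of weight $(0,0)$ and $p_i,y_a$ of weight $(1,0)$, and non-holomorphic fields $A^a$ of weight $(0,1)$ and $\nu_a$ of weight $(1,0)$. All indices run from $1$ to $n$. The non-zero holomorphic propagators are
$$\la x^i(z)\,p_k(w)\ra=\frac{\hbar\,\delta^i_k}{z-w},\qquad\la y_a(z)\,y_b(w)\ra=-\frac{\hbar\,\delta_{ab}}{(z-w)^2}.$$
The fields $A^a$ and $\nu_a$ are contracted as $\db Y^a$ and $\partial Y^a$, for a field $Y$ with the propagator $\hbar\,\delta^{ab}G_s$. So the $AA$ and $\nu A$ propagators are $\hbar C_s$ and $\hbar D_s$, where
$$C_s=(s-1)\,|z|^{2s}/\bar z^2,\qquad D_s=s\,|z|^{2s-2},\qquad D_0=\delta.$$
For $\on{Re}s\gg0$ they vanish at $z=0$ to high order, so it makes no difference whether self-contractions are included. The field $\nu$ will occur only in insertions, never in a Lagrangian. From now on $S$ is the scheme of Lemma \ref{lem:MS} for the fields $x,p,y,A$.

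The operators in $x$ and $p$, with coefficients in $\C[[x,\hbar]]$, form a vertex algebra $\V=\bigoplus_{h\ge0}\V_h$ (see \cite{FB}). The $y_a$'s generate a vertex algebra $\mathcal H$. We write $u_{(k)}w$ for the coefficient of $(z-z')^{-k-1}$ in the expansion of $u(z)w(z')$. A formal section $u=(v,\alpha)$ of $T\oplus T^*$ is identified with $v^ip_i+\alpha_i\partial x^i\in\V_1$. Wick's theorem gives
\begin{equation}\label{OPE}
\begin{aligned}
u_{1(1)}u_2&=-\hbar\,\la u_1,u_2\ra-\hbar^2\tr(v_1'v_2'),\\
u_{1(0)}u_2&=-\hbar\,[u_1,u_2]-\hbar^2\tr(dv_1'\,v_2').
\end{aligned}
\end{equation}
Here $v'$ is the Jacobi matrix of $v$, $\la u_1,u_2\ra=\alpha_1(v_2)+\alpha_2(v_1)$, and $[u_1,u_2]=([v_1,v_2],\mathcal L_{v_1}\alpha_2-\iota_{v_2}d\alpha_1)$ is the Courant bracket. We put
$$e^0_a=p_a-\tfrac12\partial x^a,\qquad K_a=e_a^0+y_a.$$
The $e_a^0$ form an orthonormal frame of $V_-$ for $Q=\frac12\delta$, and the $K_a$ have no contractions with each other.

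\begin{rem}
In \eqref{first} the kinetic term of $A$ is generated by the 2-point function of the currents. We have already given $A$ the corresponding propagator $C_0$. The role of $y$ is to cancel this 2-point function, so that it is not counted twice.
\end{rem}

\subsection{Scaling and changes of the frame}

Call a Lagrangian \emph{special} if it is of the form
$$L=L_\V+\chi A^ay_a,\qquad\chi\in C_c^\infty(\C),$$
where $L_\V$ involves only $x,p,A$. For special Lagrangians we consider two insertions. The first one is $I^{\rm sc}=\hbar\frac d{d\tau}|_0S^\tau$. The second depends on a matrix $m_{ab}(x)$ and on a source $u$. With $M^b=A^am_{ab}(x)$, it is
$$I^m=\int u\,\bigl(\{M^b\nu_b\}-\chi\{M^by_b\}\bigr)\Big|_{\nu=0}.$$
Setting $\nu=0$ is compatible with \eqref{fact}, since $D_0$ vanishes outside the origin.

Lemma \ref{lem:main} gives local maps $\B$ and $\xi^m$ such that
$$I^{\rm sc}=S[\B],\qquad I^m=S[\xi^m].$$
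At each step of the recursion we integrate by parts, so that $\B$ and $\xi^m$ do not contain $\partial A$.

\begin{prop}\label{prop:noy}
For special $L$, none of $L_s-L$, $\B$, $\xi^m$ involves $y$. We have $\B=O(\hbar)$. If $L_\V=A^ae_a+f$, where $e_a$ and $f$ take values in $\V_1$ and $\V_0$, then $\xi^m=uA^am_{ab}e_b+O(\hbar)$.
\end{prop}
\begin{proof}
For special $L$, the functional $\mathcal Z(L)$ depends on $y$ only through the factor $\exp(\int\chi A^ay_a/\hbar)$. Let $\partial_{\dot y}$ be the derivative in a holomorphic direction $\dot y$, and put
$$\nabla_s=\partial_{\dot y}-\int\chi\,\dot y_a\Bigl(\frac{A^a}\hbar+C_s*\frac\delta{\delta A^a}+D_s*\frac\delta{\delta\nu_a}\Bigr).$$
By Wick's theorem $\nabla_sS_s(L)=0$. The operator $\nabla_s-\partial_{\dot y}$ is regular and raises the order. Suppose that the counterterms below order $N$ are free of $y$, so that $L+Z_{<N}$ is special. Then $\partial_{\dot y}$ annihilates the polar part in order $N$, and $Z_N$ is free of $y$ as well.

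Similarly, $\nabla_sS_s\{\mathcal O\}=S_s\{\partial_{\dot y}\mathcal O\}$ and $\partial_{\dot\nu}S_s\{\mathcal O\}=S_s\{\partial_{\dot\nu}\mathcal O\}$. By the uniqueness in Lemma \ref{lem:MS}, the map $\mathcal O\mapsto\mathcal O_s$ commutes with $\partial_{\dot y}$ and $\partial_{\dot\nu}$. Let $\nabla$ be $\nabla_0$ without its $\delta/\delta\nu$ term. As $D_0=\delta$, we get
$$\nabla\{M^b\nu_b\}=\chi\,\dot y_b\{M^b\},\qquad\nabla\{M^by_b\}=\dot y_b\{M^b\}.$$
Thus $\nabla I^m=0$. Also $\nabla I^{\rm sc}=0$, because the equation $\nabla S=0$ is dilation invariant. If $\xi_{<N}$ is free of $y$, then $L+\epsilon\xi_{<N}$ is special and so $\nabla S[\xi_{<N}]=0$. For either insertion $I$, the lowest term $(I-S[\xi_{<N}])_N$ is therefore annihilated by $\partial_{\dot y}$. The first claim follows by induction.

At $s=0$ trees are dilation invariant, so $\B=O(\hbar)$. In a tree, the line $D_0=\delta$ merges the vertex $M^b\nu_b$ with a vertex of $L$ and produces $M^b(e_b+\chi y_b)$. Hence $I^m$ and $S[uM^be_b]$ have the same trees.
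\end{proof}

Now take $L=A^a(e_a+y_a)+jf$, with constant $e_a\in\V_1$ and $f\in\V_0$, with $u=1$, and with a source $j$ of weight $(1,1)$. For weight reasons,
\begin{equation}\label{components}
\B=A^a\,\B_a(e)+j\,\Gamma'_ef,\qquad\xi^m=A^a\,\xi_a^m(e)+j\,\Gamma^m_ef.
\end{equation}
At each order, $\B_a(e)$ and $\xi^m_a(e)$ are in $\V_1$, and $\Gamma'_e,\Gamma^m_e$ are linear operators on $\V_0$ divisible by $\hbar$.

\subsection{Naturality and convergence}

\begin{prop}\label{prop:nat}
At each order, $\B_a(e)$ is a finite linear combination of iterated vertex algebra products of the elements $e_b+y_b\in\V\otimes\mathcal H$, with the indices other than $a$ contracted in pairs. The coefficients are universal elements of $\R[\hbar^{\pm1}]$. The same holds for $\xi_a^m(e)$, with one additional factor $m_{bc}$ or $m_{bc}y_c$.
\end{prop}
\begin{proof}
The operation $\loc$ commutes with restriction to a subspace of sources, so we may take $L=\chi A^a(e_a+y_a)$. By the proof of Lemma \ref{lem:loc}, $\loc D$ is determined by the values of $D$ on polynomial configurations and on sources that are polynomials times a fixed cutoff. Only the terms of weight $\le1$ in the Taylor coefficients of $x,p,y$ are needed.

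Let $w_1,\dots,w_N\in\V\otimes\mathcal H$ have the weights $h_1,\dots,h_N$. The sum over their contractions, expanded in these Taylor coefficients, is the vertex algebra expression $w_1(z_1)\cdots w_N(z_N)|0\ra$. Its component of a given weight is
$$\prod_{i<k}(z_i-z_k)^{-h_i-h_k}$$
times a homogeneous polynomial, whose coefficients are universal linear combinations of iterated products of the $w_i$'s.

The principal value is linear, so we may apply it to this expression instead of to individual graphs. The remaining steps in the recursions of Lemmas \ref{lem:main} and \ref{lem:MS} are: multiplying by $C_s$ and $D_s$, integrating, taking Laurent coefficients, and differentiating in $\tau$. They act only on the scalar functions multiplying the iterated products. Integration by parts uses $\partial w=w_{(-2)}|0\ra$. The claim follows by induction on the order, first for the counterterms and then for $\B$ and $\xi^m$. The coefficients are real because all steps commute with $\phi(z)\mapsto\overline{\phi(\bar z)}$.
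\end{proof}

\begin{lem}\label{lem:charge}
Let $L=\chi A^aK_a+L'$, where $L'$ involves only $x,p,A$. At each order in $L'$, the series $L_s$, $\mathcal O_s$, $\B$ and $\xi^m$ are polynomial in $\chi$. So are the values of $S_s(L_s)$ and $S_s\{\mathcal O_s\}$ at $x=p=y=0$.
\end{lem}
\begin{proof}
Use $K_a$, $x^a$ and $y_a-\partial x^a$ as generators, and give them the charges $1$, $-1$ and $0$. The only non-zero contractions are between $K$ and $x$, and of $y-\partial x$ with itself. So graphs and counterterms conserve the charge. Each vertex $\chi A^aK_a$ adds $1$, and the total charge of the other vertices is bounded below. An operator of weight $\le(1,1)$ has charge at most $1$, and the value at $x=p=y=0$ has charge $0$. This bounds the number of vertices $\chi A^aK_a$.
\end{proof}

\begin{defn}
A \emph{frame} in a graded vertex algebra over $\C[[\hbar]]$ is an $n$-tuple $e_a$ of elements of weight one with $e_{a(1)}e_b=\hbar\,\delta_{ab}$. A frame in $\V$ is \emph{normalized} if its coefficients agree with those of $e_a^0$ at $x=\hbar=0$.
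\end{defn}

Let $e$ be a normalized frame. All terms of $A^a(e_a-e_a^0)$ have degree $\ge3$. By Lemma \ref{lem:charge}, the sums over all orders in \eqref{components} therefore converge $(x,\hbar)$-adically, for any $m\in\on{Mat}_n(\V_0)$. By Proposition \ref{prop:noy} and \eqref{OPE}, the $\C[[\hbar]]$-linear map
$$m\longmapsto\bigl(\hbar^{-1}\xi^m_a(e)_{(1)}e_b\bigr)_{ab}$$
is the identity modulo $\hbar$, hence invertible. This justifies the following definition.

\begin{defn}\label{def:beta}
For a normalized frame $e$ we set
$$\beta_a(e)=\B_a(e)+\xi_a^m(e),\qquad\Gamma_e=\Gamma_e'+\Gamma_e^m,$$
where $m\in\on{Mat}_n(\V_0)$ is the unique matrix such that $\beta_a(e)_{(1)}e_b=0$ for all $a,b$.
\end{defn}

Both $\beta$ and $\Gamma$ are $O(\hbar)$. The equation $\dot e=\beta(e)$ is thus uniquely solvable as a power series in $\hbar$, and it preserves the set of normalized frames.

\section{Comparison with the $\sigma$-model}

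By \emph{coordinates} we mean $\varphi\in\V_0^n$ with $\varphi^i=x^i+O(x^2,\hbar)$.

\begin{thm}\label{thm:sigma}
For every $\sigma$-model scheme there is a map $\Phi$, sending a normalized frame $e$ and coordinates $\varphi$ to an element $\Phi(e,\varphi)\in\mathcal Q$, with the following properties.
\begin{enumerate}
\item Each Taylor coefficient of $\Phi(e,\varphi)$ is a polynomial in finitely many Taylor coefficients of $e$ and $\varphi$. The map is homogeneous for the degree, i.e.\ each power of $\hbar$ comes with two derivatives.
\item Modulo $\hbar$, $\Phi(e,\varphi)$ is the tensor $Q$ whose $V_-$ is spanned by the $e_a$'s, written in the coordinates $X=\varphi(x)$.
\item $\Phi$ sends the vector field $\dot e=\beta(e)$, $\dot\varphi=\Gamma_e\varphi$ to $\beta^\sigma$.
\item A change of $\varphi$ is a field redefinition. Namely, $\Phi$ is the value at constant sources of a local map, and on solutions of $\partial\db X=0$ the family $S^\sigma\circ\Phi$ does not depend on $\varphi$.
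\end{enumerate}
\end{thm}

The rest of this section is the proof. We first sum the quadratic vertices of the chiral system. The result is a family for the fields $X$, and $\Phi$ is obtained from it by Lemma \ref{lem:main}.

\subsection{Summing the quadratic vertices}

Our sources will be $\lambda=(L',\varphi')$. Here $L'$ is a Lagrangian in $x,p,A$, and $\varphi'^i$ are polynomials in $x$ with coefficients in $C_c^\infty(\C)$. These coefficients have weight $(0,0)$, and their degrees are chosen so that $\varphi'$ has degree 1.

Let $U$ be a disc containing the supports, and let $\chi=1$ near $\bar U$. For $q\in C_c^\infty(U,\C^n)$ put $j=-\db q$ and
\begin{equation}\label{L}
L=\chi A^aK_a+j_ix^i+L'+j_i\varphi'^i.
\end{equation}
This Lagrangian is special. By Lemma \ref{lem:charge} we may treat $\chi$ as an actual function, while working order by order in $\lambda$ and $q$.

For $\lambda=0$ all connected graphs are trees, since the $K_a$'s do not contract with each other. In that case the counterterms and $\B$ vanish. For general $\lambda$ they are therefore supported in $\on{supp}\lambda$, where $\chi=1$. Thus
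$$L_s=\chi A^aK_a+j_ix^i+L_s',$$
where $L'_s$ is independent of $\chi$ and, by Proposition \ref{prop:noy}, of $y$.

The source $j$ has weight $(1,1)$. In a local map it can appear only linearly, multiplied by an expression of weight $(0,0)$. So $\B$ and $\xi^m$ (for $u$ supported in $U$) have the form $\dot L'+j_i\dot\varphi'^i$, and we can regard them as local vector fields on the space of $\lambda$'s.

Define functionals of two smooth fields $X$ and $q$, of weights $(0,0)$ and $(1,0)$, by
$$\Psi_s=\mathcal Z(L_s')\big|_{x=X,\ p=q-\frac12\partial X,\ A=\db X},\qquad F_s=\E_{G_s}\Psi_s.$$
Here $\E_{G_s}$ acts on $X$ with $q$ fixed, and self-contractions are included. As before, $F_s$ is defined for $\on{Re}s\gg0$ and continued meromorphically.

\begin{prop}\label{prop:resum}
There is a smooth kernel $r_s$ on $U\times U$, regular in $s$, such that at $x=p=y=0$, and with $X=P(\chi A)$,
\begin{equation}\label{ST}
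S_s(L_s)=\T_sF_s.
\end{equation}
Here, with $G_s^\chi=G_s+r_s$,
$$(\T_sF)(X,q)=\exp\frac1\hbar\Bigl(\int jX+\frac12\iint j\,G_s^\chi\,j\Bigr)\cdot(\E_{r_s}F)(X+G^\chi_sj,\,q).$$
In particular, $F_s$ is regular.
\end{prop}
\begin{proof}
The vertices $\chi A^aK_a$ and $j_ix^i$ are linear in the holomorphic fields. Principal values commute with tensor products, so contracting these vertices only shifts the fields in the other vertices. The first shifts $(x,p,y)$ by $(X,-\frac12\partial X,\partial X)$. The second shifts $p$ by $-Pj=q$. On $U$ we have $A=\db X$, and therefore
$$\mathcal Z(L_s)\big|_{x=p=y=0}=e^{\int jX/\hbar}\,\Psi_s(X,q).$$

It remains to contract the $A$'s, i.e.\ to apply $\E_{G_s^\chi}$, where $\hbar G_s^\chi$ is the propagator of $P(\chi\db Y)$. On $U$,
\begin{equation}\label{cauchy}
P(\chi\db Y)=\chi Y-P(Y\db\chi).
\end{equation}
The last term is $Y$ integrated against a test function that depends smoothly on the point of $U$. So $r_s=G_s^\chi-G_s$ is smooth and regular, and completing the square gives \eqref{ST}.

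The operator $\T_s$ is regular and has a regular inverse. Every $X\in C_c^\infty(U,\C^n)$ is of the form $P(\chi A)$, and $F_s$ depends only on the germs of $X$ and $q$ along $\on{supp}\lambda$. Since $S_s(L_s)$ is regular, so is $F_s$.
\end{proof}

\begin{prop}
$\Sigma(\lambda):=F_0|_{q=\partial X}$ is a family for the fields $X$ of \S\ref{sec:betasigma}.
\end{prop}
\begin{proof}
The series $\hbar\log F_s$ is a sum of connected graphs, so it contains no negative powers of $\hbar$. Marginality follows as in Lemma \ref{lem:MS}.

For disjointly supported sources, $F_0(\lambda+\lambda')$ is obtained from $F_0(\lambda)$ and $F_0(\lambda')$ by two kinds of contractions. The operator $\E_{G_0}$ contributes $\la X(z)X(w)\ra=\hbar G_0(z-w)$. The holomorphic contractions vary $x$ and $p$ by functions that are holomorphic near the relevant support. They preserve the relations $A=\db x$ and $j=-\db(p+\frac12\partial x)$, so we can write them in terms of $X=x$ and $q=p+\frac12\partial x$:
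$$\la q(z)X(w)\ra=\frac{\hbar}{w-z}=\hbar\,\partial_zG_0,\qquad\la q(z)q(w)\ra=-\frac\hbar{(z-w)^2}=\hbar\,\partial_z\partial_wG_0.$$
Altogether $q$ is contracted exactly as $\partial X$, which proves \eqref{fact}.
\end{proof}

By Lemma \ref{lem:main} there is a local map $\Phi$ such that
$$\Sigma=S^\sigma\circ\Phi.$$
We define $\Phi(e,\varphi)\in\mathcal Q$ by evaluating it at the constant sources $L'=A^a(e_a-e_a^0)$ and $\varphi'=\varphi-x$. Property (1) holds because $\Phi$ preserves the degree. Property (4) holds because $\varphi'$ enters $\Sigma$ only multiplied by $j=-\partial\db X$.

\subsection{The flow}

\begin{prop}\label{prop:flow}
We have $\int\beta^\sigma(\Phi(\lambda))=\int d\Phi(\B)$ and $\int d\Phi(\xi^m)=0$.
\end{prop}
\begin{proof}
The distributions $1/z$ and $C_0$ are homogeneous, so $G_0^{\chi_\tau}(e^\tau z,e^\tau w)=G_0^\chi(z,w)$. The same rescaling therefore changes $r_0$ to $r_0+2\tau$, and \eqref{ST} gives
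$$S^\tau=\T_0(\E_{2\tau}F_0^\tau).$$
Differentiate at $\tau=0$, use $I^{\rm sc}=S[\B]$, cancel $\T_0$, and set $q=\partial X$. The result is $\frac d{d\tau}|_0\E_{2\tau}\Sigma^\tau=d\Sigma(\B)$. Local maps commute with dilations, so the first claim follows from \eqref{betadef} and \eqref{inj}.

For the second claim we first show that, for any special Lagrangian,
\begin{equation}\label{nonew}
\chi\,(M^b\nu_b)_s-(M^by_b)_s=M^b_s\,(\chi\nu_b-y_b)
\end{equation}
at every point $z$ near which $\chi$ is constant. Insert the right-hand side at $z$. The holomorphic contractions replace $y$ by $y+\partial P(\chi A)$. By \eqref{cauchy}, the combination $\chi\nu-\partial P(\chi A)$ at $z$ is contracted as $\partial P(Y\db\chi)(z)$, which is $Y$ integrated against a test function. The insertion is thus obtained from $S_s\{M_s^b(z)\}$ by multiplying by a linear function of the fields and adding a derivative in a smooth direction that is regular in $s$. So it is regular. The two sides of \eqref{nonew} now have regular insertions and differ only by negative powers of $s$. The lowest order of their difference must vanish, which proves \eqref{nonew}.

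Return to the Lagrangian \eqref{L} and set $x=p=y=\nu=0$. As in Proposition \ref{prop:resum}, $S_s\{M_s^b(z)\}=\T_sF_s^b(z)$ for a regular functional $F^b_s(z)$ of $X$ and $q$. On $U$ the factor $\chi\nu-y$ becomes $\nu-\partial X$. At $s=0$ its contraction with $X(w)$ is
$$\hbar\Bigl(\frac1{w-z}-\partial_zG_0^\chi(z,w)\Bigr)=-\hbar\,\partial_zr_0(z,w).$$
Hence, by \eqref{nonew},
\begin{align*}
I^m&=\int u(z)\Bigl(-\partial X^b(z)-\hbar\int\partial_zr_0(z,w)\frac\delta{\delta X^b(w)}\Bigr)\T_0F_0^b(z)\\
&=\T_0\int u\,(q_b-\partial X^b)\,F_0^b.
\end{align*}
The second equality follows from the definition of $\T_0$ and from $\partial G_0*j=-Pj=q$. On the other hand, $I^m=S[\xi^m]=\hbar\,\T_0\,dF_0(\xi^m)$. Cancelling $\T_0$ and setting $q=\partial X$ gives $d\Sigma(\xi^m)=0$, and we conclude by \eqref{inj}.
\end{proof}

Evaluating Proposition \ref{prop:flow} at constant sources, with $m$ as in Definition \ref{def:beta}, proves property (3).

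\subsection{The classical limit}

Modulo $\hbar$, the series $\hbar\log\Sigma$ is a sum of trees with the vertices $L'+j\varphi'$, where $j=-\partial\db X$. Put $\varpi=p-\frac12\partial x$ and $\omega=\db x-A$. The lines coming from $\E_{G_0}$ treat $(x,\varpi,\omega)$ as $(X,-\partial X,0)$. Adding the holomorphic lines, we find that the only non-zero total propagators are
$$\la x\,x\ra=\hbar G_0,\qquad\la\varpi\,\omega\ra=\hbar\,\delta.$$
The background is $x=X$, $\varpi=\omega=0$. These are the Feynman rules for the quadratic action
$$\int\bigl(\tfrac12\partial x^i\db x^i+\varpi_i\omega^i\bigr)=\int\bigl(p_i\db x^i-A^ae_a^0\bigr).$$

We may take $X$ compactly supported, so that $X=G_0*j$. The sum of trees, plus $\frac12\int jX$, is then the formal critical value of
$$\int\bigl(\tfrac12x^i\partial\db x^i-\varpi_i\omega^i+L'+j_i(x^i+\varphi'^i)\bigr)$$
over $x\in G_0*C_c^\infty$ and $\varpi,\omega\in C_c^\infty$. Eliminate $\varpi$ and $\omega$ order by order, and use $\tilde X=x+\varphi'$ as the new variable. Both steps are local and change the integrand only on $\on{supp}\lambda$, up to a compactly supported total derivative. We get
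$$\int\bigl(\tfrac12\tilde X^i\partial\db\tilde X^i+L^{\rm cl}(\lambda)+j_i\tilde X^i\bigr)$$
for a local map $L^{\rm cl}$. Its critical value is the sum of trees of $S^\sigma(L^{\rm cl})$, plus $\frac12\int jX$. Comparing order by order, we find $\int\Phi=\int L^{\rm cl}$ modulo $\hbar$.

Where $L'=A^a(e_a-e_a^0)$, we are eliminating $p$ and $A$ from \eqref{first}. The equation for $p$ is $\db x=A^av_a$, and what remains is $A^a\alpha_a(\partial x)=-Q(\partial x,\db x)$. This proves property (2) and completes the proof of Theorem \ref{thm:sigma}.\qed

\section{Poisson-Lie T-duality}

Let $\g$ be a real quadratic Lie algebra and $\h\subset\g$ a Lagrangian subalgebra. Then $\g\times\mathsf G/\mathsf H$ is an exact Courant algebroid whose constant sections have the bracket and the pairing of $\g$ \cite{S,SV}. We fix a point of $\mathsf G/\mathsf H$ and coordinates near it, and identify this algebroid locally with the standard $T\oplus T^*$. Each $u\in\g$ thus becomes a section $(v_u,\alpha_u)$.

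\subsection{Quantizing the currents}

Let $\mathcal K$ be the Killing form of $\g$, and put $\la\,,\ra_\hbar=\la\,,\ra+\frac\hbar2\mathcal K$. Let $\U(\g)$ be the affine vertex algebra over $\C[[\hbar]]$ generated by $\g$, with
$$u_{(0)}w=-\hbar\,[u,w],\qquad u_{(1)}w=-\hbar\,\la u,w\ra_\hbar.$$
The next statement is in the spirit of \cite{GMS,AG}. What matters for us is that the shift of the level is the same for all $\h$.

\begin{prop}\label{prop:currents}
There are 1-forms $\theta_u$, linear in $u\in\g$, such that $u\mapsto(v_u,\alpha_u+\hbar\theta_u)$ extends to a homomorphism from $\U(\g)$ to the $\beta\gamma$-system of $\mathsf G/\mathsf H$.
\end{prop}
\begin{proof}
Write $\mathcal L_u$ and $\iota_u$ for the operations given by $v_u$. By \eqref{OPE} we need
\begin{align}
\iota_u\theta_w+\iota_w\theta_u+\tr(v_u'v_w')&=\tfrac12\mathcal K(u,w),\label{th1}\\
\mathcal L_u\theta_w-\iota_wd\theta_u+\tr(dv_u'\,v_w')&=\theta_{[u,w]}.\label{th2}
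\end{align}
In the coordinate frame of $T\oplus T^*$, the operator $[u,\cdot\,]$ is $v_u+\mu_u$. The matrix $\mu_u$ is block triangular, with the diagonal blocks $-v_u'$ and $(v_u')^T$. Hence
$$\tr(\mu_u\mu_w)=2\tr(v_u'v_w'),\qquad\tr(d\mu_u\,\mu_w)=2\tr(dv_u'\,v_w').$$

Let $R$ be the matrix expressing the constant sections in the coordinate frame. Put $\varrho=dR\,R^{-1}$ and $a_u=R\ad_uR^{-1}$. The equation $v_uR+\mu_uR=R\ad_u$ says that $\iota_u\varrho=a_u-\mu_u$. Together with $d\varrho=\varrho^2$ and $da_u=[\varrho,a_u]$, it gives
\begin{gather*}
\mathcal L_u\varrho=-d\mu_u-[\mu_u,\varrho],\qquad\mathcal L_ua_w=a_{[u,w]}-[\mu_u,a_w],\\
\mathcal L_u\mu_w=\mu_{[u,w]}+\iota_wd\mu_u-[\mu_u,\mu_w].
\end{gather*}
For $\vartheta_u=\tr\bigl(\varrho\,(a_u+\mu_u)\bigr)$ we obtain
\begin{align*}
\iota_u\vartheta_w+\iota_w\vartheta_u&=2\mathcal K(u,w)-2\tr(\mu_u\mu_w),\\
\mathcal L_u\vartheta_w&=\vartheta_{[u,w]}-\tr\bigl(d\mu_u(a_w+\mu_w)\bigr)+\tr(\varrho\,\iota_wd\mu_u),\\
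d\vartheta_u&=-\tfrac13\iota_u\tr\varrho^3-\tr(\varrho\,d\mu_u).
\end{align*}
The last two equations imply
$$\mathcal L_u\vartheta_w-\iota_wd\vartheta_u=\vartheta_{[u,w]}-2\tr(d\mu_u\,\mu_w)+\tfrac13\iota_w\iota_u\tr\varrho^3.$$
Choose a 2-form $\eta$ with $d\eta=-\frac1{12}\tr\varrho^3$. Since $\mathcal L_u\iota_w\eta-\iota_wd\iota_u\eta=\iota_{[u,w]}\eta+\iota_w\iota_ud\eta$, the forms $\theta_u=\frac14\vartheta_u+\iota_u\eta$ satisfy \eqref{th1} and \eqref{th2}.
\end{proof}

\subsection{The duality with spectators}

Let $k\ge0$ be the number of spectators, and put $n=k+\frac12\dim\g$. Consider the Courant algebroid
$$E=T\R^k\oplus T^*\R^k\oplus\g$$
over $\R^k$, with a generalized metric $E=V_+\oplus V_-$. The metric may depend arbitrarily on the spectators and may mix the summands. For each $\h$ it pulls back to an exact Courant algebroid over $\R^k\times\mathsf G/\mathsf H$ and defines a $\sigma$-model there. This is the local form of PL T-duality with spectators \cite{S,SV}.

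Let $\U$ be the tensor product of $\U(\g)$ with the $\beta\gamma$-system of $\R^k$. Its weight-one part consists of the formal sections of $E$ at $0$, with coefficients in $\C[[\hbar]]$. Any orthonormal frame of $V_-$ can be corrected, order by order in $\hbar$, to a frame $e$ in $\U$. We only consider frames of this kind.

Proposition \ref{prop:currents} gives a homomorphism $\kappa_\h:\U\to\V$, which in weight one is the pullback of sections modulo $\hbar$. Since $V_-$ is negative definite, the anchors of the pulled-back frame are linearly independent. A linear change of coordinates and a constant $B$-transformation therefore make $\kappa_\h e$ normalized. Both are automorphisms of $\V$, and we include them in $\kappa_\h$.

\begin{thm}\label{thm:PL}
Suppose that $\g$ has a Lagrangian subalgebra. There is a vector field $\beta^E=O(\hbar)$ on the frames in $\U$, depending only on $E$, with the following property.

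Let $e(\tau)$ be a solution of $\dot e=\beta^E(e)$. Choose any Lagrangian subalgebra $\h\subset\g$, any point of $\mathsf G/\mathsf H$, and any $\sigma$-model scheme. Define $\varphi(\tau)$ by $\dot\varphi=\Gamma_{\kappa_\h e}\varphi$ and $\varphi(0)=x$. Then
$$Q_\h(\tau)=\Phi\bigl(\kappa_\h e(\tau),\varphi(\tau)\bigr)$$
satisfies the renormalization group equation $\dot Q_\h=\beta^\sigma(Q_\h)$ to all orders in $\hbar$. Modulo $\hbar$, $Q_\h$ is the classical background on $\R^k\times\mathsf G/\mathsf H$ given by $V_\pm$.
\end{thm}
\begin{proof}
Evaluate the universal expressions of Proposition \ref{prop:nat} in $\U\otimes\mathcal H$, and take their components in $\U_1[\hbar^{-1}]$. This defines $\B_a(e)$ and $\xi_a^m(e)$, order by order, for frames in $\U$ and for $m\in\on{Mat}_n(\U_0)$. The definition does not involve $\h$. As $\kappa_\h$ is a homomorphism, it sends these elements to $\B_a(\kappa_\h e)$ and $\xi_a^{\kappa_\h m}(\kappa_\h e)$.

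In weights $0$ and $1$ the map $\kappa_\h$ is injective modulo $\hbar$. It is a continuous injection of linearly compact spaces, hence a closed embedding. So the series converge in $\U_1$ because they do so in $\V_1$. For the same reason $\B=O(\hbar)$ and $\xi_a^m=m_{ab}e_b+O(\hbar)$ hold in $\U_1$.

Definition \ref{def:beta} therefore makes sense in $\U$, and we let $\beta^E$ be the result. The uniqueness of $m$ implies
$$\kappa_\h\,\beta^E(e)=\beta(\kappa_\h e)$$
for every $\h$. Now apply Theorem \ref{thm:sigma}.
\end{proof}

\begin{rem}
The universality of $\Phi$ is essential here. Near a point where the one-loop flow does not vanish, one could match two flows by straightening them. Theorem \ref{thm:PL} says that a single polynomial redefinition works for all $\g$, $\h$ and $V_\pm$ at once, fixed points included.
\end{rem}

\subsection{The duality without spectators}

For $k=0$, a frame is a basis of a subspace $V_-\subset\g[[\hbar]]$ with $\la e_a,e_b\ra_\hbar=-\delta_{ab}$. We now take $V_+$ and all contractions w.r.t.\ $\la\,,\ra_\hbar$.

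\begin{prop}\label{prop:lie}
The vector field $\beta^\g$ descends to the space of generalized metrics. It equals $\sum_{\ell\ge1}\hbar^\ell\beta_\ell$, where $\beta_\ell\in\on{Hom}(V_-,V_+)$ is a finite linear combination, with universal real coefficients, of contractions of $2\ell$ structure constants with the projectors $\Pi_\pm$ onto $V_\pm$.
\end{prop}
\begin{proof}
The algebra $\U(\g)\otimes\mathcal H$ is the affine vertex algebra of $\g\oplus\R^n$, where the $y_a$'s span the central summand $\R^n$. An iterated product of weight one is thus a sum of iterated brackets multiplied by pairings of iterated brackets.

The elements $e_a+y_a$ pair to zero with each other. So every non-zero pairing contains a bracket, except for at most one in $\xi^m$, which involves the explicit $y$. Only finitely many terms therefore have a given number $r$ of brackets. Each bracket, pairing and non-holomorphic line carries a factor $\hbar$, and each vertex beyond the first carries $\hbar^{-1}$. The total power is $\hbar^{r/2}$.

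The frame indices are contracted in pairs, and $\sum_ae_a\otimes e_a=-\Pi_-$. Solving for $m$ by a geometric series preserves this form. Finally, $\beta^\g_a(e)\in V_+$ by Definition \ref{def:beta}.
\end{proof}

\begin{rem}
The following background field computation is a check and is not used elsewhere. For constant backgrounds $u_-=A^ae_a\in V_-$ and $u_+\in V_+$ (the value of the currents), the fluctuations of $A$ are governed by $\Pi_-(\db+\ad u_-)^{-1}(\partial+\ad u_+)\Pi_-$. The logarithmic divergence of its determinant gives
$$\la\beta_1(u_-),u_+\ra=-\tr(\Pi_-\ad u_-\,\Pi_+\ad u_+).$$
This is the generalized Ricci tensor $\mathrm{GRic}_{V_+,0}(u_+,u_-)$ of \cite{SV}.
\end{rem}

\section{Examples}

By Proposition \ref{prop:lie}, $\beta^\g$ is invariant under the automorphisms of $\g$ that preserve the pairing. If a group of such automorphisms preserves $V_-$, it does so along the whole flow. This holds even when the group does not act on the target $\mathsf G/\mathsf H$.

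\begin{example}[Integrable deformations]
Let $\kk$ be a compact simple Lie algebra, and let $\g=\kk\otimes\R[t]/(t^2-c)$. The pairing is the coefficient of $t$ in the bilinear extension of an invariant inner product on $\kk$. The $\kk$-invariant generalized metrics are $V_-=\kk\otimes l$, where $l$ is a negative line in $\R[t]/(t^2-c)$. They form a one-parameter family, which the flow preserves.

For $c=0$ we obtain the principal chiral model ($\h=t\kk$) and its non-abelian dual ($\h=\kk$). For $c>0$ and $\h=\kk$ we obtain the $\lambda$-model. For $c<0$ we have $\g\cong\kk\otimes\C$, and we obtain the Yang-Baxter $\sigma$-model ($\h$ is the solvable Iwasawa summand) and its PL dual ($\h=\kk$). See \cite{K} for these identifications.

By Theorem \ref{thm:PL}, each of these models, with the corrections given by $\Phi$, is renormalizable to all loops with one running coupling. Dual models have the same $\beta$-function. The existence of such corrections for integrable models was studied, and verified at two loops in examples, in \cite{HLT}.
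\end{example}

\begin{example}[Exact fixed points]
If $\beta^\g$ vanishes at $V_-$, then the frame $e(\tau)$ is constant and only $\varphi$ runs. For every $\h$, the corrected $\sigma$-model on $\mathsf G/\mathsf H$ is then scale invariant to all orders, up to a field redefinition.

This happens whenever $V_-$ is a Lie subalgebra of $\g$. Indeed, all iterated brackets of the $e_a$'s then lie in $V_-[[\hbar]]$, and so does $\beta^\g_a(e)$. As it also lies in $V_+$, it vanishes. For instance, let $\g=\kk\oplus\kk$ with opposite pairings on the two summands, and let $V_-$ be the negative summand. The diagonal $\h$ gives the WZW model. All its PL duals therefore have corrections that make them scale invariant to all orders in $\alpha'$.
\end{example}

\end{document}
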